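\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\dif{{\mathord{{\rm d}}}}
\def\mR{{\mathbb R}}
\def\mC{{\mathbb C}}
\def\mE{{\mathbb E}}
\def\mP{{\mathbb P}}
\def\mI{{\mathbb I}}
\def\sL{{\mathscr L}}
\def\sA{{\mathscr A}}
\def\sB{{\mathscr B}}
\def\tr{\operatorname{tr}}
\def\<{\langle}
\def\>{\rangle}
\allowdisplaybreaks

\begin{document}
\title[Degenerate diffusion operators with jumps]{A sharp well-posedness criterion for degenerate diffusion operators with jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
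We study time-dependent diffusion operators with jumps on $\mR^d$ whose diffusion matrix may degenerate and whose L\'evy kernel is not assumed comparable to any reference measure. Suppose that the noise spreads mass over balls of radius $r$ at rate at least $r^{-\alpha}$, and that the L\'evy processes obtained by freezing the coefficients at two points within distance $r$ can be coupled so as to separate at rate at most $r^{-\beta}$. We prove that if $\beta<\alpha$, then the martingale problem and the forward equation are well posed, and there is a strong Feller heat kernel. Uniqueness can fail whenever $\beta>\alpha$. In particular, the Lipschitz condition in It\^o's theorem for SDEs with jumps can be lowered, for weak solutions, to H\"older continuity of any order above $1-\alpha/2$. For systems driven by independent stable processes with different indices, the critical H\"older exponent is $1-\alpha_{\min}/\alpha_{\max}$.
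\end{abstract}

\maketitle

\section{Introduction}

A \emph{triplet} $\tau=(a,b,\mu)$ consists of a symmetric non-negative definite $d\times d$ matrix $a$, a vector $b\in\mR^d$ and a L\'evy measure $\mu$ on $\mR^d\setminus\{0\}$. With $\bar z:=z1_{\{|z|\leq1\}}$, it defines the L\'evy generator
$$
\sL^\tau f(x):=\frac12\sum_{i,j=1}^da_{ij}\partial^2_{ij}f(x)+b\cdot\nabla f(x)+\int\big(f(x+z)-f(x)-\bar z\cdot\nabla f(x)\big)\mu(\dif z).
$$
By Courr\`ege's theorem, an operator on test functions that obeys the positive maximum principle has this form at each point, up to a killing term. So the general diffusion operator with jumps is
\begin{equation}\label{L}
\sL_tf(x):=\sL^{\tau(t,x)}f(x),\qquad \tau(t,x)=\big(a(t,x),b(t,x),\mu_{t,x}\big),
\end{equation}
where the triplet depends measurably on $(t,x)\in[0,\infty)\times\mR^d$. Its probabilistic counterpart is the SDE
\begin{equation}\label{SDE}
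\dif X_t=\sigma(t,X_t)\dif W_t+b_0(t,X_t)\dif t+\int_{E_0}g(t,X_{t-},z)\tilde N(\dif t,\dif z)+\int_{E\setminus E_0}g(t,X_{t-},z)N(\dif t,\dif z).
\end{equation}
Here $W$ is a Brownian motion, and $N$ is an independent Poisson random measure with $\sigma$-finite intensity $\nu$ on a Polish space $E$, where $\nu(E\setminus E_0)<\infty$.

There are two classical routes to uniqueness. It\^o's theorem allows any noise but needs Lipschitz coefficients. Perturbation methods allow rough coefficients, but they need the part of highest order to be non-degenerate. For example, Chen, Hu, Xie and Zhang \cite{CHXZ} ask about weak solutions of \eqref{SDE} and their densities in the absence of Lipschitz conditions. They construct and estimate the heat kernel when $a$ is H\"older continuous and uniformly elliptic and the jumps have lower order.

This paper gives a criterion for the general operator \eqref{L} in which the part of highest order may be both rough and degenerate. The regularization may come from jumps of much lower order.

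\medskip

We first need a way to compare two triplets $\tau=(a,b,\mu)$ and $\tau'=(a',b',\mu')$. A \emph{coupling} of them consists of
\begin{itemize}
\item matrices $\sigma,\sigma'$ of the same size with $\sigma\sigma^*=a$ and $\sigma'\sigma'^*=a'$;
\item a measure $\pi$ on $\mR^{2d}\setminus\{0\}$ whose marginals, restricted to $\mR^d\setminus\{0\}$, are $\mu$ and $\mu'$.
\end{itemize}
For $r\in(0,1]$, put
$$
b^\pi_r:=b-b'+\int\big((z-z')1_{\{|z-z'|\leq r\}}-\bar z+\bar z'\big)\pi(\dif z,\dif z').
$$
The integrand is bounded and vanishes near the origin, so the integral converges. Define the \emph{separation rate}
\begin{equation}\label{S}
S_r(\tau,\tau'):=\inf\left\{\frac{|\sigma-\sigma'|^2}{r^2}+\frac{|b^\pi_r|}{r}+\int\Big(1\wedge\frac{|z-z'|^2}{r^2}\Big)\pi(\dif z,\dif z')\right\},
\end{equation}
where the infimum runs over all couplings. The expression in braces is Pruitt's function \cite{Pr} for the difference of the two coupled L\'evy processes. Its reciprocal is comparable to the mean time that they need to move a distance $r$ apart.

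Let $d\geq1$ and $K\geq1$. Our assumptions are the following.
\begin{enumerate}
\item[{\bf (HB)}] For all $(t,x)$,
$$
|a(t,x)|+|b(t,x)|+\int(1\wedge|z|^2)\mu_{t,x}(\dif z)\leq K,
$$
and $\sup_{t,x}\mu_{t,x}(|z|>R)\to0$ as $R\to\infty$.
\item[{\bf (HN$^\alpha$)}] For all $(t,x)$ and $r\in(0,1]$,
$$
a(t,x)+\int_{|z|\leq r}z\otimes z\,\mu_{t,x}(\dif z)\geq K^{-1}r^{2-\alpha}\mI_{d\times d}.
$$
\item[{\bf (HS$^\beta$)}] For all $t\geq 0$, $r\in(0,1]$ and $|x-y|\leq r$,
$$
S_r\big(\tau(t,x),\tau(t,y)\big)\leq Kr^{-\beta}.
$$
\end{enumerate}
Note that {\bf (HN$^\alpha$)} is only a lower bound. The order of $\sL_t$ may take any value between $\alpha$ and $2$, and may depend on time, position and direction. No regularity in $t$ is assumed, and the coefficients need not be continuous in $x$.

By a \emph{solution of the forward equation} on $[s,\infty)$ we mean a measurable family $(\rho_t)_{t\geq s}$ of probability measures such that
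\begin{equation}\label{FP}
\rho_t(f)=\rho_s(f)+\int_s^t\rho_u(\sL_uf)\dif u,\qquad t\geq s,\ f\in C^2_c(\mR^d).
\end{equation}
Our main result is the next theorem.

\begin{theorem}\label{main}
Assume {\bf (HB)}, {\bf (HN$^\alpha$)} and {\bf (HS$^\beta$)} with $0\leq\beta<\alpha\leq2$.
\begin{enumerate}[\rm (1)]
\item (Martingale problem) For every initial time and initial law, the martingale problem for $(\sL_t,C^2_c(\mR^d))$ has exactly one solution. It is a strong Markov process.
\item (Forward equation) For every $s\geq0$ and every probability measure $\rho_s$, equation \eqref{FP} has exactly one solution.
\item (Heat kernel) For all $0\leq s<t$ and $x\in\mR^d$, the transition probability has a density $p(s,x;t,\cdot)$. For each $\eta\in(0,(\alpha-\beta)/4)$ and all $v\in\mR^d$,
\begin{equation}\label{regy}
\int_{\mR^d}|p(s,x;t,y+v)-p(s,x;t,y)|\dif y\leq C\big((t-s)\wedge1\big)^{-1/2}|v|^\eta.
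\end{equation}
\item (H\"older estimate) For each $\eta\in(0,\alpha/2)$ and all $x,x'\in\mR^d$,
\begin{equation}\label{regx}
\int_{\mR^d}|p(s,x;t,y)-p(s,x';t,y)|\dif y\leq C\big((t-s)\wedge1\big)^{-1/2}|x-x'|^\eta.
\end{equation}
\end{enumerate}
The constants depend only on $d,K,\alpha,\beta$ and $\eta$.
\end{theorem}

\begin{remark}\rm
Suppose that {\bf (HB)} holds and that $\sL_tf$ is continuous in $x$ for all $f\in C^2_b(\mR^d)$. Then for (1) it is enough that each point be the center of a closed ball on which the other two assumptions hold, with exponents $\beta<\alpha$ depending on the ball. To see this, compose $\tau(t,\cdot)$ with the projection onto the ball and use the localization principle \cite[Theorems 4.6.1 and 4.6.2]{EK}.
\end{remark}

We give three consequences. In all of them the H\"older conditions refer to the variable $x$ and are uniform in the other variables. The first is a H\"older version of It\^o's theorem.

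\begin{corollary}\label{ito}
In \eqref{SDE}, let $|\sigma|+|b_0|+\int_{E_0}|g|^2\dif\nu$ be bounded, and let $|g(t,x,z)|$ be dominated on $E\setminus E_0$ by a finite measurable function of $z$. Suppose that for some $\gamma\in(0,1]$ and all $|x-y|\leq1$,
\begin{align*}
|\sigma(t,x)-\sigma(t,y)|^2&+|x-y|\,|b_0(t,x)-b_0(t,y)|\\
&+\int_{E_0}|g(t,x,z)-g(t,y,z)|^2\nu(\dif z)\leq K|x-y|^{2\gamma}.
\end{align*}
Suppose also that $a=\sigma\sigma^*$ and $\mu_{t,x}=\nu\circ g(t,x,\cdot)^{-1}$ satisfy {\bf (HN$^\alpha$)} for some $\alpha\in(0,2]$. If
$$
\gamma>1-\alpha/2,
$$
then \eqref{SDE} has a weak solution, unique in law, and all the conclusions of Theorem \ref{main} hold.
\end{corollary}

The second concerns the operator of \cite{CHXZ}, with no ellipticity assumption on the diffusion.

\begin{corollary}\label{deg}
Let $\alpha\in(0,2)$, $a=\sigma\sigma^*$ and $\mu_{t,x}(\dif z)=\kappa(t,x,z)|z|^{-d-\alpha}\dif z$, where $\sigma$ and $b$ are bounded and $K^{-1}\leq\kappa\leq K$. Suppose that $\sigma$ is $\gamma$-H\"older with $\gamma>1-\alpha/2$, and that $b$ and $\kappa$ are $\gamma'$-H\"older with $\gamma'>(1-\alpha)\vee0$. Then the conclusions of Theorem \ref{main} hold. If $\alpha>1$, then $b$ may be merely bounded and measurable.
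\end{corollary}

The third concerns a noise whose order depends on the direction. Let $Z$ be a symmetric L\'evy process in $\mR^d$ with Gaussian covariance $a_Z$ and L\'evy measure $\nu$. Assume that for some $0<\alpha\leq\bar\alpha\leq2$,
\begin{equation}\label{Z}
K^{-1}r^{2-\alpha}\mI_{d\times d}\leq \Sigma(r):=a_Z+\int_{|z|\leq r}z\otimes z\,\nu(\dif z)\leq Kr^{2-\bar\alpha}\mI_{d\times d},\qquad r\in(0,1].
\end{equation}
If the coordinates of $Z$ are independent symmetric stable processes with indices $\alpha_i$, then \eqref{Z} holds with $\alpha=\min\alpha_i$ and $\bar\alpha=\max\alpha_i$.

\begin{corollary}\label{aniso}
Let $A(t,x)$ be a bounded $d\times d$ matrix with bounded inverse, and suppose that it is $\gamma$-H\"older with
$$
\gamma>1-\alpha/\bar\alpha.
$$
Let $b$ be bounded, and if $\alpha\leq1$ let it be $\gamma'$-H\"older with $\gamma'>1-\alpha$. Then
\begin{equation}\label{AZ}
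\dif X_t=A(t,X_{t-})\dif Z_t+b(t,X_t)\dif t
\end{equation}
has a weak solution, unique in law, and the conclusions of Theorem \ref{main} hold.
\end{corollary}

The exponents $1-\alpha/2$ and $1-\alpha/\bar\alpha$ cannot be lowered, even when there is no drift.

\begin{theorem}\label{sharp}
Let $0<\alpha<\bar\alpha\leq2$ and $0<\gamma<1-\alpha/\bar\alpha$. Let $L$ be a one-dimensional symmetric $\bar\alpha$-stable process (a standard Brownian motion if $\bar\alpha=2$), and let $Z$ be an independent symmetric $\alpha$-stable process in $\mR^d$. There is a bounded vector field $\sigma$, $\gamma$-H\"older in $x$, such that
\begin{equation}\label{ex}
\dif X_t=\sigma(t,X_{t-})\dif L_t+\dif Z_t,\qquad X_0=0,
\end{equation}
has two weak solutions with different laws, in each of the following cases:
\begin{enumerate}[\rm (i)]
\item $d\geq4$, with $\sigma$ independent of $t$;
\item $d\geq2$ and $\bar\alpha=2$.
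\end{enumerate}
\end{theorem}

\begin{remark}\rm
(a) Take $\bar\alpha=2$ and $Z$ rotationally invariant. Then \eqref{ex} satisfies {\bf (HB)}, {\bf (HN$^\alpha$)} and {\bf (HS$^{2-2\gamma}$)}. So for $d\geq2$ and $\alpha<2$, Theorem \ref{main} is false for every $\beta>\alpha$. For $d\geq 3$ and $\alpha=2$ it is false already when $\beta=2$, by Nadirashvili's example \cite{Na}.

(b) In case (i), let $d=4$, let $Z$ have independent coordinates, and append $L$ to $X$ as a fifth coordinate. We obtain \eqref{AZ} with $b=0$, with independent stable noises, and with a bounded, H\"older continuous, time-independent triangular matrix $A$ of determinant one. Bass and Chen \cite{BC} proved uniqueness for bounded continuous non-degenerate $A$ when all the indices are equal. Their theorem therefore does not extend to unequal indices.
\end{remark}

Let us compare these results with earlier work. When $a$ is continuous and uniformly elliptic, uniqueness goes back to Komatsu \cite{Ko} and Stroock \cite{St}; see \cite{CHXZ,XZ} for heat kernels and singular drifts. Hoh \cite{Ho} treats symbols that are smooth in $x$ and comparable to a fixed L\'evy exponent. Stable-like operators are studied in \cite{Ba,BT,Ji}, and $L^p$-estimates for square-Dini kernels were recently obtained in \cite{DJK}. A drift whose order exceeds that of the noise is allowed in \cite{CZZ} and in the general parametrix construction of Knopova, Kulik and Schilling \cite{KKS}. The threshold $1-\alpha$ for such drifts was found by Tanaka, Tsuchiya and Watanabe \cite{TTW}. In these works the principal part of the noise is non-degenerate, so they do not apply to the operator in Corollary \ref{deg}.

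For \eqref{AZ} with unequal indices, Chaker \cite{Ch} proved uniqueness when $A$ is diagonal. The closest result to Corollary \ref{aniso} is due to Kulczycki, Kulik and Ryznar \cite{KKR}. They treat noises with independent coordinates and general matrices under the condition $\gamma>\bar\alpha/\alpha-1$, together with H\"older continuity in time. For unequal indices this is strictly stronger than our condition, and it cannot hold once $\bar\alpha\geq2\alpha$. Densities for equations with H\"older coefficients, without uniqueness, were obtained in \cite{DF,FJR}. To our knowledge, Theorem \ref{main} and the two thresholds for the noise coefficient are new.

Our criterion does not contain all of the results just quoted. It requires a power gap between the two rates, so it says nothing about logarithmic moduli or the borderline $\beta=\alpha<2$. It also requires bounded coefficients, and it gives integrated rather than pointwise bounds on the heat kernel.

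\medskip

The proof uses neither a parametrix nor any regularity theory for the backward equation. Take two solutions of \eqref{FP} with the same initial law. Choose one of them by tossing a coin, sample a point from it at time $t$, and observe that point with an error of size $r$. Let $I_r$ measure the information about the coin in this observation, and let $V_r$ measure the information that is lost because of the error. Since both solutions use the same coefficients at each point, only the lost information can make $I_r$ grow, and it does so at rate about $r^{-\beta}V_r$. On the other hand, the noise erases the information carried by the scales between $r$ and $2r$ at rate about $r^{-\alpha}$. After integrating in time we get, up to a negligible error,
$$
\int V_{2r}\,\dif t\leq(1+Cr^{\delta})\int V_r\,\dif t\qquad\text{for some }\delta>0.
$$
These factors have a finite product over dyadic scales, and $V_r\to0$ as $r\to0$. Hence there is no information at any scale, and the two solutions agree.

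Several ingredients have precedents. Transport distances between L\'evy measures are used in \cite{Kol,GMS}, and a scale-dependent compensated drift is used in \cite{KKS}. Mollifying a forward equation by a positive kernel appears in \cite{Fi}, and entropy proofs of uniqueness for non-degenerate diffusions appear in \cite{BKRS}. The summation over scales was suggested by the square-summability criterion for $g$-measures \cite{JO}. Absolute continuity is deduced from a Besov estimate, as in \cite{DF}. The examples combine the Peano phenomenon of \cite{TTW} with the known fact that tangential noise pushes a martingale outward (see, e.g., \cite{CR}).

\medskip

Section 2 collects standard facts and proves some estimates for operators with constant coefficients. Theorem \ref{main} is proved in Section 3, the corollaries in Section 4, and Theorem \ref{sharp} in Section 5.

We use $|\cdot|$ for the Euclidean norm of vectors and tensors, and $\|\cdot\|_1$ for both the $L^1$-norm and the total variation norm. The letters $C,c$ stand for positive constants that may change from line to line, and $f\preceq g$ stands for $f\leq Cg$.

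\section{Preliminaries}

\subsection{Martingale problems}
A solution of the martingale problem with initial time $s$ is a law on the Skorokhod space $D([s,\infty);\mR^d)$ under which $f(X_t)-\int_s^t\sL_uf(X_u)\dif u$ is a martingale for every $f\in C^2_c(\mR^d)$. Its one-dimensional marginals solve \eqref{FP}. Under {\bf (HB)}, cutoff and mollification show that $C^2_c$ may be replaced by $C_c^\infty$ or by $C^2_b$, both here and in \eqref{FP}. We use the following standard facts.

\begin{enumerate}
\item[(F1)] Solutions for a family of operators that satisfy {\bf (HB)} uniformly form a tight family, provided that their initial laws are tight \cite[Theorem VI.4.18]{JS}.
\item[(F2)] If {\bf (HB)} holds and $x\mapsto\sL_tf(x)$ is continuous for all $t$ and all $f\in C^2_b$, then a solution exists for every initial time and law \cite[Theorem IX.2.31]{JS}.
\item[(F3)] Suppose that for every initial time and law a solution exists, and that any two have the same one-dimensional marginals. Then the solutions are unique and strong Markov (\cite[Theorems 4.4.2 and 4.4.6]{EK}, applied to $(t,X_t)$).
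\item[(F4)] The laws of the weak solutions of \eqref{SDE} are exactly the solutions of the martingale problem for its generator \cite[Theorems II.2.42 and III.2.26]{JS}.
\end{enumerate}

\subsection{Comparison of two L\'evy generators}
Write $\delta_zf:=f(\cdot+z)-f$ and $\|F\|_{x,r}:=\sup_{|y-x|\leq r}|F(y)|$. For a triplet $\tau$ and $f\in C^2_b(\mR^d)$, set
\begin{align*}
\Gamma^\tau f(x)&:=|\sqrt a\,\nabla f(x)|^2+\int|\delta_zf(x)|^2\mu(\dif z),\\
\Gamma^\tau_rf(x)&:=r^2|\sqrt a\,\nabla^2f(x)|^2+\int\Big(|\delta_zf(x)|^2+r^2\|\nabla\delta_zf\|^2_{x,r}\Big)\mu(\dif z),\\
M_rf(x)&:=r|\nabla f(x)|+r^2\|\nabla^2f\|_{x,r}.
\end{align*}
Both $\Gamma^\tau f$ and $\Gamma^\tau_rf$ are linear in $\tau$, and
\begin{equation}\label{cdc}
\sL^\tau(f^2)=2f\sL^\tau f+\Gamma^\tau f.
\end{equation}

\begin{lemma}\label{comp}
Let $r\in(0,1]$ and $S:=S_r(\tau,\tau')$. For every $f\in C^2_b(\mR^d)$,
$$
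|\sL^\tau f-\sL^{\tau'}f|\leq4\sqrt S\,\big(\Gamma^\tau_rf+\Gamma^{\tau'}_rf\big)^{1/2}+S\,M_rf.
$$
\end{lemma}

\begin{proof}
It suffices to fix a coupling and to prove the bound with $S$ replaced by the expression in braces in \eqref{S}. Write $v:=z-z'$. Since $\nabla^2f$ is symmetric,
$$
\sL^\tau f(x)-\sL^{\tau'}f(x)=\tfrac12\tr\big((\sigma-\sigma')^*\nabla^2f(x)(\sigma+\sigma')\big)+b^\pi_r\cdot\nabla f(x)+\int R\,\dif\pi,
$$
where
$$
R:=f(x+z)-f(x+z')-1_{\{|v|\leq r\}}v\cdot\nabla f(x).
$$
The trace term is bounded by $\frac12r\sqrt S\,(|\sqrt a\,\nabla^2f(x)|+|\sqrt{a'}\,\nabla^2f(x)|)$, and the drift term by $Sr|\nabla f(x)|$.

If $|v|>r$, then $|R|\leq|\delta_zf(x)|+|\delta_{z'}f(x)|$. If $|v|\leq r$, then
$$
R=\big(\delta_{z'}f(x+v)-\delta_{z'}f(x)\big)+\big(f(x+v)-f(x)-v\cdot\nabla f(x)\big).
$$
So in both cases
$$
|R|\leq\Big(1\wedge\frac{|v|}r\Big)\Big(|\delta_zf(x)|+|\delta_{z'}f(x)|+r\|\nabla\delta_{z'}f\|_{x,r}\Big)+\Big(1\wedge\frac{|v|^2}{r^2}\Big)r^2\|\nabla^2f\|_{x,r}.
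$$
Integrate against $\pi$, and apply the Cauchy--Schwarz inequality to the first product. Each of the three summands in it depends on only one of $z,z'$ and vanishes when that variable is zero. Their squares are therefore integrated against $\mu$ or $\mu'$, and the bound follows.
\end{proof}

\begin{lemma}\label{comp2}
Assume {\bf (HB)} and {\bf (HS$^\beta$)}. Let $t\geq0$, $y,y'\in\mR^d$ and $r\in(0,1]$. Put $\tau=\tau(t,y)$ and $\tau'=\tau(t,y')$, and let $\Lambda\geq1+|y-y'|/r$. Then for all $f\in C^2_b(\mR^d)$,
\begin{equation}\label{C}
|\sL^\tau f-\sL^{\tau'}f|\leq Cr^{-\beta/2}\Lambda^2\big(\Gamma^\tau_rf+\Gamma^{\tau'}_rf+r^{-\beta}(M_rf)^2\big)^{1/2}\quad\text{on }\mR^d,
\end{equation}
where $C=C(d,K)$.
\end{lemma}

\begin{proof}
For $r\leq R\leq1$ and any coupling,
$$
\frac{|b^\pi_r-b^\pi_R|}r\leq\int_{|z-z'|\leq R}\frac{|z-z'|^2}{r^2}\dif\pi.
$$
Hence $S_r\leq2(R/r)^2S_R$. If $|y-y'|\leq1$, we use this with $R=r\vee|y-y'|$ and apply {\bf (HS$^\beta$)}. Otherwise we take $R=1$ and observe that the coupling $(\sqrt a,\sqrt{a'},\mu\otimes\delta_0+\delta_0\otimes\mu')$ gives $S_1\leq C(d,K)$. In both cases $S_r(\tau,\tau')\leq Cr^{-\beta}\Lambda^2$, and Lemma \ref{comp} gives \eqref{C}.
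\end{proof}

\subsection{Weighted estimates}
From here to the end of Section 3 we fix
\begin{equation}\label{par}
0<\eps<\frac{\alpha-\beta}5,\qquad N:=4+\frac2\eps,\qquad q:=5+\frac{4N}\eps.
\end{equation}
Constants may depend on $d,K,\alpha,\beta$ and $\eps$, but never on $r\in(0,1]$. Define the probability densities
$$
\phi(x):=c_{d,q}(1+|x|^2)^{-(d+q)/2},\qquad\phi_r(x):=r^{-d}\phi(x/r).
$$
Direct calculation gives
\begin{equation}\label{phi}
|\nabla^k\phi_r|\leq C_kr^{-k}\phi_r,\qquad\phi_r(\cdot+v)\preceq\phi_r\ \text{ for }|v|\leq2r,\qquad\phi_{ur}\preceq\phi_r\ \text{ for }1\leq u\leq2.
\end{equation}
Let $\xi,\xi'$ be two random vectors, each with density $\phi$ and not necessarily independent. Put $\Lambda:=3+|\xi|+|\xi'|$. By the choice of $q$,
\begin{equation}\label{tail}
\mE\big[\Lambda^4;\Lambda^4>r^{-\eps}\big]\leq r^N\,\mE\Lambda^{4+4N/\eps}\preceq r^N.
\end{equation}

In the next two lemmas, $y\in\mR^d$ is arbitrary and
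$$
\<F\>:=\int_{\mR^d}F(x)\phi_r(x-y)\dif x.
$$
We also fix an integer $n\geq1+(N+2)(d+2)/(2\eps)$.

\begin{lemma}\label{interp}
For every $w\in C^\infty_b(\mR^d)$,
\begin{equation}\label{int}
r^2\big\<\|\nabla w\|^2_{\cdot,r}\big\>\preceq r^{-\eps}\<w^2\>+r^{N+2}\|r^n\nabla^nw\|_\infty^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda:=r^{\eps/(d+2)}$ and $|x'-x|\leq r$. Let $P$ be the Taylor polynomial of $w$ at $x'$ of degree $n-1$. All norms on polynomials of this degree are equivalent, so by scaling and Taylor's formula,
\begin{align*}
(\lambda r)^2|\nabla w(x')|^2&\preceq(\lambda r)^{-d}\int_{B(x',\lambda r)}P^2\\
&\preceq(\lambda r)^{-d}\int_{B(x,2r)}w^2+\lambda^{2n}\|r^n\nabla^nw\|^2_\infty.
\end{align*}
Divide by $\lambda^2$, take the supremum over $x'$, and integrate against $\phi_r(x-y)\dif x$ using the second bound in \eqref{phi}. This gives \eqref{int}, because $\lambda^{-d-2}=r^{-\eps}$ and $\lambda^{2n-2}\leq r^{N+2}$.
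\end{proof}

For a function that is smooth at scale $r$, every quantity on the right of \eqref{C} can now be bounded by $\Gamma^\tau f$ and $\Gamma^{\tau'}f$ on average.

\begin{lemma}\label{energy}
Let $\tau$ satisfy the inequalities in {\bf (HB)} and {\bf (HN$^\alpha$)}. Let $f\in C^\infty_b(\mR^d)$ satisfy $\|\nabla^kf\|_\infty\preceq r^{-k}$ for $0\leq k\leq n+1$. Then
\begin{align}
\<\Gamma^\tau_rf\>&\preceq r^{-\eps}\<\Gamma^\tau f\>+r^N,\label{e1}\\
r^2\<|\nabla f|^2\>&\preceq r^{\alpha-\eps}\<\Gamma^\tau f\>+r^N,\label{e2}\\
r^{-\beta}\<(M_rf)^2\>&\preceq\<\Gamma^\tau f\>+r^{N-2}.\label{e3}
\end{align}
\end{lemma}

\begin{proof}
(i) Apply \eqref{int} to the components $w$ of $\sqrt a\,\nabla f$, for which $\|r^n\nabla^nw\|_\infty\preceq r^{-1}$. Apply it also to $w=\delta_zf$, for which $\|r^n\nabla^nw\|_\infty\preceq r^{-1}(1\wedge|z|)$. Integrating in $z$ against $\mu$ gives \eqref{e1}.

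\medskip
(ii) Let $\lambda\in(0,1]$, $|z|\leq\lambda r$ and $w:=z\cdot\nabla f$. Since $\delta_zf(x)=\int_0^1w(x+uz)\dif u$, we have
$$
|w(x)-\delta_zf(x)|\leq\lambda r\|\nabla w\|_{x,r}.
$$
Moreover $\|r^n\nabla^nw\|_\infty\preceq|z|/r$. So by \eqref{int} there is $C_1\geq1$ with
$$
\<w^2\>\leq2\<|\delta_zf|^2\>+C_1\lambda^2\big(r^{-\eps}\<w^2\>+r^N|z|^2\big).
$$
Choose $\lambda^2=r^\eps/(2C_1)$. Then
$$
\<|z\cdot\nabla f|^2\>\leq4\<|\delta_zf|^2\>+r^{N+\eps}|z|^2,\qquad|z|\leq\lambda r.
$$
Integrate against $\mu$, add $\<|\sqrt a\,\nabla f|^2\>$, and use {\bf (HN$^\alpha$)} at radius $\lambda r$. This yields
$$
K^{-1}(\lambda r)^{2-\alpha}\<|\nabla f|^2\>\leq4\<\Gamma^\tau f\>+Kr^{N+\eps}.
$$
As $\lambda^{2-\alpha}\geq\lambda^2$, we obtain \eqref{e2}.

\medskip
(iii) Apply \eqref{int} to $w=r\partial_if$ and then use \eqref{e2}:
$$
\<(M_rf)^2\>\preceq r^{2-\eps}\<|\nabla f|^2\>+r^N\preceq r^{\alpha-2\eps}\<\Gamma^\tau f\>+r^{N-\eps}.
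$$
Since $\beta+2\eps<\alpha\leq2$, this implies \eqref{e3}.
\end{proof}

\section{Proof of Theorem \ref{main}}

In Subsections 3.1--3.3 we use only {\bf (HB)}, {\bf (HN$^\alpha$)} and inequality \eqref{C}. This will matter in the proof of existence.

\subsection{A differential inequality}
Let $\rho^+$ and $\rho^-$ be two solutions of \eqref{FP} on $[s,\infty)$. Fix $r\in(0,1]$ and a vector $e$ with $|e|\leq r$. We will take $e=0$ to prove uniqueness, and $\rho^+=\rho^-$ to prove that densities exist. Define
$$
m^\pm_t(x):=\int\phi_r(x\mp e-y)\rho^\pm_t(\dif y),\qquad H_t:=\frac{m^+_t-m^-_t}{m^+_t+m^-_t}.
$$
The functions $m_t^\pm$ are positive, and $|\nabla^km^\pm_t|\leq C_kr^{-k}m^\pm_t$ by \eqref{phi}. Therefore, whatever the measures $\rho_t^\pm$ are,
\begin{equation}\label{H}
|H_t|\leq1,\qquad\|\nabla^kH_t\|_\infty\leq C_kr^{-k}\quad(k\geq1).
\end{equation}

For fixed $t$ we introduce random variables as follows. Let $\theta$ be a uniform random sign. Given $\theta=\pm1$, let $Y$ have law $\rho^\pm_t$. Let $\xi$ have density $\phi$ and be independent of $(\theta,Y)$, and put
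$$
U:=Y+\theta e+r\xi.
$$
Given $\theta=\pm1$, the density of $U$ is $m^\pm_t$. Hence $H_t(U)=\mE[\theta\,|\,U]$. Set
$$
\zeta:=\mE[\theta\,|\,Y,U]-H_t(U)
$$
and
$$
I_r(t):=\mE H_t(U)^2,\qquad V_r(t):=\mE\zeta^2,\qquad G_r(t):=r^2\,\mE|\nabla H_t(U)|^2.
$$

\begin{proposition}\label{key}
The function $I_r$ is Lipschitz on $[s,\infty)$, and for almost every $t$,
\begin{equation}\label{DI}
I_r'(t)+c\,r^{\eps-\alpha}G_r(t)\leq Cr^{-\beta-2\eps}V_r(t)+Cr^{N-2}.
\end{equation}
\end{proposition}

\begin{proof}
(i) We first compute $I_r'$. By \eqref{FP}, for each $x$ the map $t\mapsto m^\pm_t(x)$ is Lipschitz, with almost everywhere derivative
$$
\dot m^\pm_t(x)=\int\sL^{\tau(t,y)}\big[\phi_r(x\mp e-\cdot)\big](y)\,\rho^\pm_t(\dif y).
$$
By Taylor's formula and {\bf (HB)}, the $L^1(\dif x)$-norm of the integrand is at most $C\|\phi_r\|_{W^{2,1}}$, uniformly in $(t,y)$. Now
$$
I_r(t)=\int_{\mR^d}\frac{(m^+_t-m^-_t)^2}{2(m^+_t+m^-_t)}\dif x,
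$$
and the partial derivatives of this integrand with respect to $m^\pm_t$ are the bounded functions $\frac12(\pm2H_t-H_t^2)$. The chain rule and Fubini's theorem show that $I_r$ is Lipschitz and that, for almost every $t$,
$$
I_r'(t)=\frac12\sum_\pm\int_{\mR^d}(\pm2H_t-H_t^2)\,\dot m^\pm_t\,\dif x.
$$

Fix such a $t$, and write $H=H_t$ and $\tau=\tau(t,Y)$. An operator with a constant triplet $\tau_0$ commutes with translations. So for $F\in C^2_b$,
$$
\int_{\mR^d}F(x)\,\sL^{\tau_0}\big[\phi_r(x\mp e-\cdot)\big](y)\dif x=\mE\,(\sL^{\tau_0}F)(y\pm e+r\xi).
$$
Taking $F=\pm2H-H^2$ and using \eqref{cdc}, we find
$$
I_r'=\mE\big[2\theta\,\sL^\tau H(U)-\sL^\tau(H^2)(U)\big]=2\,\mE\big[(\theta-H(U))\sL^\tau H(U)\big]-D,
$$
where $D:=\mE\,\Gamma^\tau H(U)<\infty$. The variable $\sL^\tau H(U)$ is a bounded function of $(Y,U)$, because $\rho^+$ and $\rho^-$ solve the same equation. We may therefore condition on $(Y,U)$, which gives
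\begin{equation}\label{id}
I_r'+D=2\,\mE\big[\zeta\,\sL^\tau H(U)\big].
\end{equation}

(ii) Let $(\theta',Y',\xi')$ be a copy of $(\theta,Y,\xi)$ that, given $U$, has the same law and is independent of it. Put $\tau':=\tau(t,Y')$. Since $\mE[\zeta\,|\,U]=0$, conditional independence gives
$$
\mE\big[\zeta\,\sL^{\tau'}H(U)\big]=0.
$$
Also $U=Y'+\theta'e+r\xi'$, and so
$$
1+|Y-Y'|/r\leq\Lambda:=3+|\xi|+|\xi'|.
$$
Thus \eqref{id}, \eqref{C} and the Cauchy--Schwarz inequality yield
\begin{align*}
I_r'+D&=2\,\mE\big[\zeta\,(\sL^\tau H-\sL^{\tau'}H)(U)\big]\\
&\leq Cr^{-\beta/2}\big(\mE[\zeta^2\Lambda^4]\big)^{1/2}\Big(\mE\big[\Gamma^\tau_rH(U)+\Gamma^{\tau'}_rH(U)+r^{-\beta}(M_rH(U))^2\big]\Big)^{1/2}.
\end{align*}

(iii) The pairs $(Y,U)$ and $(Y',U)$ have the same law, so the two $\Gamma_r$-terms have equal expectations. Given $(\theta,Y)$, the triplet $\tau$ is fixed and $U$ has density $\phi_r(\cdot-Y-\theta e)$. By \eqref{H}, Lemma \ref{energy} applies conditionally on $(\theta,Y)$. From \eqref{e1}, \eqref{e3} and Young's inequality we get
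\begin{align*}
I_r'+D&\leq Cr^{-\beta/2}\big(\mE[\zeta^2\Lambda^4]\big)^{1/2}\big(r^{-\eps}D+r^{N-2}\big)^{1/2}\\
&\leq\tfrac12D+Cr^{-\beta-\eps}\mE[\zeta^2\Lambda^4]+Cr^{N-2}.
\end{align*}
Since $|\zeta|\leq2$, \eqref{tail} gives $\mE[\zeta^2\Lambda^4]\leq r^{-\eps}V_r+Cr^N$. Hence
$$
I_r'+\tfrac12D\leq Cr^{-\beta-2\eps}V_r+Cr^{N-2}.
$$
Finally, \eqref{e2} gives $r^{\eps-\alpha}G_r\preceq D+r^{N-2}$, and \eqref{DI} follows.
\end{proof}

\subsection{Uniqueness and stability}
In this subsection $e=0$. Then $\mE[\theta\,|\,Y,U]=h(Y)$, where
$$
h:=\frac{\dif(\rho^+_t-\rho^-_t)}{\dif(\rho^+_t+\rho^-_t)}
$$
does not depend on $r$. Put $I_0(t):=\mE h(Y)^2$. As $H_t(U)=\mE[h(Y)\,|\,U]$, we have
\begin{equation}\label{proj}
V_r(t)=I_0(t)-I_r(t)=\min_F\mE\big|h(Y)-F(Y+r\xi)\big|^2,
\end{equation}
where the minimum is over bounded Borel functions $F$. Also
\begin{equation}\label{TV}
\|\rho^+_t-\rho^-_t\|_1=2\,\mE|h(Y)|\leq2I_0(t)^{1/2}.
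\end{equation}

\begin{lemma}\label{scale}
For every $t\geq s$ we have $V_r(t)\to0$ as $r\to0$, and
\begin{equation}\label{two}
V_{2r}(t)^{1/2}\leq V_r(t)^{1/2}+C\big(r^{-\eps}G_r(t)+r^N\big)^{1/2},\qquad0<r\leq\tfrac12.
\end{equation}
\end{lemma}

\begin{proof}
For bounded continuous $F$, \eqref{proj} gives $\limsup_{r\to0}V_r(t)\leq\mE|h(Y)-F(Y)|^2$. Such functions are dense in $L^2(\rho_t^++\rho_t^-)$, which proves the first claim.

Let $H$ be the function $H_t$ at scale $r$, and use it as a competitor in \eqref{proj} at scale $2r$. By Minkowski's inequality,
\begin{align*}
V_{2r}^{1/2}&\leq V_r^{1/2}+\big(\mE|H(Y+2r\xi)-H(Y+r\xi)|^2\big)^{1/2}\\
&\leq V_r^{1/2}+\int_1^2\big(\mE\big[|\xi|^2r^2|\nabla H(Y+ur\xi)|^2\big]\big)^{1/2}\dif u.
\end{align*}
By \eqref{H} and \eqref{tail}, the event $\{|\xi|^2>r^{-\eps}\}$ contributes at most $Cr^N$ to the last expectation. Its complement contributes at most $Cr^{-\eps}G_r$, because $\phi_{ur}\preceq\phi_r$.
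\end{proof}

In particular $I_0=\lim_{r\to0}I_r$ and $V_r=I_0-I_r$ are measurable in $t$.

\begin{theorem}\label{stab}
Let $\rho^\pm$ be two solutions of \eqref{FP} on $[s,\infty)$.
\begin{enumerate}[\rm (i)]
\item If $\rho^+_s=\rho^-_s$, then $\rho^+_t=\rho^-_t$ for all $t\geq s$.
\item If $\rho^+_s$ and $\rho^-_s$ are the Dirac masses at $x$ and $x'$, then
$$
\int_s^{s+1}\|\rho^+_t-\rho^-_t\|_1^2\,\dif t\preceq|x-x'|^{\alpha-4\eps}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Set $v(r):=\big(\int_s^{s+1}V_r(t)\dif t\big)^{1/2}$. Integrating \eqref{DI} and using $I_r\geq0$ and $G_r\geq0$, we obtain
\begin{align}
r^{-\eps}\int_s^{s+1}G_r(t)\dif t&\preceq r^{\alpha-2\eps}I_r(s)+r^{\alpha-\beta-4\eps}v(r)^2+r^{N-2},\label{a1}\\
\sup_{s\leq t\leq s+1}I_r(t)&\preceq I_r(s)+r^{-2}v(r)^2+r^{N-2}.\label{a2}
\end{align}
Take the $L^2(s,s+1)$-norm in \eqref{two} and insert \eqref{a1}. Since $\alpha-\beta-4\eps>\eps$, this gives
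\begin{equation}\label{rec}
v(2r)\leq(1+Cr^{\eps/2})\,v(r)+Cr^{\alpha/2-\eps}I_r(s)^{1/2}+Cr^{N/2-1},\qquad0<r\leq\tfrac12.
\end{equation}

Fix $r\in(0,1]$ and apply \eqref{rec} at the scales $2^{-k}r$, $k\geq1$. The product $\prod_{k\geq1}(1+C2^{-k\eps/2})$ is finite, and $v(2^{-k}r)\to0$ by Lemma \ref{scale} and bounded convergence. Therefore
$$
v(r)\preceq\Theta(r)+r^{N/2-1},\qquad\Theta(r):=\sum_{k\geq1}(2^{-k}r)^{\alpha/2-\eps}I_{2^{-k}r}(s)^{1/2}.
$$
Combining this with \eqref{TV}, $I_0=I_r+V_r$ and \eqref{a2}, and recalling that $N-4=2/\eps$, we arrive at
\begin{equation}\label{fin}
\int_s^{s+1}\|\rho^+_t-\rho^-_t\|_1^2\,\dif t\preceq I_r(s)+r^{-2}\Theta(r)^2+r^{2/\eps},\qquad r\in(0,1].
\end{equation}

(i) Here $I_r(s)=0$ for all $r$. Letting $r\to0$ in \eqref{fin} shows that $\rho^+_t=\rho^-_t$ for almost every $t\in[s,s+1]$. Solutions of \eqref{FP} are weakly continuous, so equality holds on all of $[s,s+1]$. Repeat the argument on successive unit intervals.

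\medskip
(ii) We may assume that $0<\ell:=|x-x'|\leq1$. Since $H_s=\tanh\big(\frac12\log(m_s^+/m_s^-)\big)$ and $\log\phi$ is Lipschitz, we have $I_r(s)^{1/2}\preceq1\wedge(\ell/r)$ for every $r$. As $0<\alpha/2-\eps<1$, summing two geometric series gives $\Theta(r)\preceq\ell^{\alpha/2-\eps}$. Now take $r=\ell^\eps$ in \eqref{fin}.
\end{proof}

\subsection{Existence of densities}

\begin{theorem}\label{dens}
Let $\rho$ solve \eqref{FP} on $[s,\infty)$, and put $\eta:=(\alpha-\beta-3\eps)/4$. For every $t>s$, the measure $\rho_t$ has a density, and
\begin{equation}\label{besov}
\|\rho_t(\cdot+v)-\rho_t\|_1\preceq\big((t-s)\wedge1\big)^{-1/2}|v|^\eta,\qquad v\in\mR^d.
\end{equation}
\end{theorem}

\begin{proof}
(i) Apply Proposition \ref{key} with $\rho^+=\rho^-=\rho$ and $|e|\leq r$. Write $m_t:=\rho_t*\phi_r$, so that $m_t^\pm=m_t(\cdot\mp e)$. By \eqref{phi}, translation by a vector of length at most $2r$ changes $m_t$ by a bounded factor. Hence
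\begin{align*}
I_r(t)=\mE[\theta H_t(U)]&=\frac12\int_{\mR^d}\big(H_t(x+e)-H_t(x-e)\big)m_t(x)\dif x\\
&\leq\frac r2\int_{-1}^1\!\int_{\mR^d}|\nabla H_t(x)|\,m_t(x-ue)\dif x\,\dif u\\
&\preceq r\,\mE|\nabla H_t(U)|\leq G_r(t)^{1/2}.
\end{align*}
As $V_r\leq1$, inequality \eqref{DI} becomes
$$
I_r'\leq-AI_r^2+B,\qquad A:=cr^{\eps-\alpha},\quad B:=Cr^{-\beta-2\eps}.
$$
The function $(A(t-s))^{-1}+\sqrt{B/A}$ is a supersolution of this Riccati equation and blows up at $t=s$. It therefore dominates $I_r(t)$. Since $\|m_t^+-m_t^-\|_1=2\mE|H_t(U)|\leq2I_r(t)^{1/2}$, we conclude that
\begin{equation}\label{shift}
\|\delta_v(\rho_t*\phi_r)\|_1\preceq T^{-1/2}r^\eta\quad\text{for }|v|\leq2r,\qquad T:=(t-s)\wedge1.
\end{equation}

(ii) It remains to remove the mollifier. The density $\phi$ is a mixture of centered Gaussian densities, so $\hat\phi$ is positive, and smooth away from the origin. Choose a Schwartz function $\psi$ such that $\hat\psi$ is supported in the unit ball and equals $1$ near $0$. Define $k_1,\dots,k_d$ by
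$$
\hat k_j(\omega):=\frac{\big(\hat\psi(\omega)-\hat\psi(2\omega)\big)({\rm e}^{-i\omega_j}-1)}{\hat\phi(\omega)\sum_{l=1}^d|{\rm e}^{i\omega_l}-1|^2}.
$$
Then $\hat k_j\in C^\infty_c$, so $k_j\in L^1$. With $e_j$ the coordinate vectors and $\psi_r:=r^{-d}\psi(\cdot/r)$, we have
$$
\psi_1-\psi_2=\sum_{j=1}^dk_j*\delta_{e_j}\phi.
$$
By scaling and \eqref{shift}, the function $F_r:=\rho_t*(\psi_r-\psi_{2r})$ satisfies $\|F_r\|_1\preceq T^{-1/2}r^\eta$. So the series in the identity of distributions
$$
\rho_t=\rho_t*\psi_2+\sum_{l\geq0}F_{2^{-l}}
$$
converges in $L^1$, and $\rho_t$ has a density. By Bernstein's inequality, $\|\delta_vF_r\|_1\preceq(1\wedge|v|/r)\|F_r\|_1$. Also $\|\delta_v(\rho_t*\psi_2)\|_1\preceq1\wedge|v|$. Summing over dyadic $r$ gives \eqref{besov}.
\end{proof}

\subsection{Existence of solutions and conclusion}

\begin{lemma}\label{exist}
Under the assumptions of Theorem \ref{main}, the martingale problem has a solution for every initial time $s$ and every initial law.
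\end{lemma}

\begin{proof}
Let $\varrho_k$ be standard mollifiers supported in $B(0,1/k)$. Let $\sL^k_t$ be the operator \eqref{L} with triplets
$$
\tau^k(t,x):=\int_{\mR^d}\tau(t,x-v)\varrho_k(v)\dif v.
$$
These satisfy {\bf (HB)} and {\bf (HN$^\alpha$)} uniformly in $k$. They also satisfy \eqref{C} with the same constant. Indeed, apply \eqref{C} to the points $y-v$ and $y'-v$, average over $v$, and use Jensen's inequality together with the linearity of $\sL^\tau$ and $\Gamma^\tau_r$ in $\tau$.

By (F2), the martingale problem for $\sL^k_t$ has a solution $\mP^k$ with the given initial law. By (F1), we may assume that $\mP^k$ converges weakly to some $\mP$. Let $\rho^k_t$ and $\rho_t$ be the marginals. Let $J$ be the set of times $t>s$ with $\mP(X_t=X_{t-})=1$; its complement in $(s,\infty)$ is countable. For $t\in J$ we have $\rho^k_t\to\rho_t$ weakly. By Theorem \ref{dens}, tightness and the Kolmogorov--Riesz theorem, the sequence $(\rho^k_t)_k$ is relatively compact in $L^1$. Thus $\rho_t$ has a density and
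\begin{equation}\label{L1}
\|\rho^k_t-\rho_t\|_1\to0,\qquad t\in J.
\end{equation}

Let $f\in C^\infty_c$. The function $\sL^{\tau(t,y)}f$ is Lipschitz, uniformly in $(t,y)$. So $|\sL^k_tf-\varrho_k*\sL_tf|\leq C_f/k$, and for each $t$ we have $\sL^k_tf\to\sL_tf$ boundedly and almost everywhere. Let $\Phi$, with $|\Phi|\leq1$, be a continuous function of the values of $X$ at finitely many times in $J$. For $t\in J$ and any bounded continuous $F$, \eqref{L1} and weak convergence give
$$
\limsup_{k\to\infty}\big|\mE^k[\Phi\,\sL^k_tf(X_t)]-\mE[\Phi\,\sL_tf(X_t)]\big|\leq2\rho_t(|\sL_tf-F|).
$$
The right side can be made arbitrarily small, so the left side is zero. By bounded convergence in time, we can pass to the limit in
$$
\mE^k\Big[\Phi\Big(f(X_{t_2})-f(X_{t_1})-\int_{t_1}^{t_2}\sL^k_tf(X_t)\dif t\Big)\Big]=0
$$
whenever $t_1<t_2$ lie in $J$ and $\Phi$ involves only times up to $t_1$. By right continuity of paths, $\mP$ solves the martingale problem for $\sL_t$.
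\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (2) follows from Lemma \ref{exist} and Theorem \ref{stab}(i). Then (1) follows from (F3). Since $\eps$ in \eqref{par} can be taken arbitrarily small, Theorem \ref{dens} gives (3).

For (4), the Markov property shows that $\|p(s,x;t,\cdot)-p(s,x';t,\cdot)\|_1$ is non-increasing in $t$. So by Theorem \ref{stab}(ii),
$$
\big((t-s)\wedge1\big)\,\|p(s,x;t,\cdot)-p(s,x';t,\cdot)\|_1^2\preceq|x-x'|^{\alpha-4\eps},
$$
which gives \eqref{regx}.
\end{proof}

\section{Proofs of the corollaries}

In each case {\bf (HB)} follows directly from the assumptions. By (F4), it remains to check {\bf (HN$^\alpha$)} and {\bf (HS$^\beta$)} for some $\beta<\alpha$. Fix $t$ and $|x-y|\leq r\leq1$. For any coefficient $F$, write $\Delta F:=F(t,x)-F(t,y)$.

\begin{proof}[Proof of Corollary \ref{ito}]
The drift in the triplet of \eqref{SDE} is $b=b_0+\int_E(\bar g-g1_{E_0})\dif\nu$. Couple by using the same noise: take the matrices $\sigma(t,x)$ and $\sigma(t,y)$, and let $\pi$ be the image of $\nu$ under $(g(t,x,\cdot),g(t,y,\cdot))$. Then
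$$
b^\pi_r=\Delta b_0-\int_{E_0}\Delta g\,1_{\{|\Delta g|>r\}}\dif\nu+\int_{E\setminus E_0}\Delta g\,1_{\{|\Delta g|\leq r\}}\dif\nu.
$$
Hence
$$
S_r\leq\frac{|\Delta\sigma|^2}{r^2}+\frac{|\Delta b_0|}r+\frac2{r^2}\int_{E_0}|\Delta g|^2\dif\nu+2\nu(E\setminus E_0).
$$
We have $|\Delta b_0|\preceq r^{2\gamma-1}$, by the H\"older condition if $\gamma\geq1/2$ and by boundedness otherwise. So {\bf (HS$^\beta$)} holds with $\beta=2-2\gamma<\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deg}]
The lower bound on $\kappa$ gives {\bf (HN$^\alpha$)}. Let $\pi$ put the common part $\mu_{t,x}\wedge\mu_{t,y}$ on the diagonal, and pair the excess of each measure with the origin. Then
$$
b^\pi_r=\Delta b-\int_{r<|z|\leq1}z\,\Delta\kappa(z)|z|^{-d-\alpha}\dif z,
$$
and therefore
\begin{align*}
S_r&\preceq r^{2\gamma-2}+\frac{|\Delta b|}r+r^{\gamma'-1}\int_r^1u^{-\alpha}\dif u+r^{\gamma'-\alpha}\\
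&\preceq r^{2\gamma-2}+\frac{|\Delta b|}r+r^{\gamma'-(\alpha\vee1)}\log\frac2r.
\end{align*}
The middle term is $O(r^{\gamma'-1})$ if $b$ is $\gamma'$-H\"older, and $O(r^{-1})$ if $b$ is only bounded. Under the stated assumptions, each term is $O(r^{-\beta})$ for some $\beta<\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aniso}]
By symmetry of $\nu$, the triplet of \eqref{AZ} is $(Aa_ZA^*,b,\nu\circ A^{-1})$. Let $C_0\geq1$ bound $|A|$. The matrix in {\bf (HN$^\alpha$)} is at least
$$
A\,\Sigma(r/C_0)A^*\geq cr^{2-\alpha}\mI_{d\times d}.
$$
Couple again by using the same noise. By symmetry, $b^\pi_r=\Delta b$. With $u:=r^{1-\gamma}$ we have $|\Delta A|/r\preceq1/u$, and so
$$
S_r\preceq\frac{|\Delta b|}r+\frac{\tr\Sigma(u)}{u^2}+\nu(|z|>u).
$$
Summing the upper bound in \eqref{Z} over dyadic annuli gives $\nu(|z|>u)\preceq u^{-\bar\alpha}$. Hence
$$
S_r\preceq|\Delta b|/r+r^{-\bar\alpha(1-\gamma)}.
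$$
Since $\bar\alpha(1-\gamma)<\alpha$, and the drift term is handled as in the previous proof, {\bf (HS$^\beta$)} holds for some $\beta<\alpha$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

Put $\beta:=\bar\alpha(1-\gamma)$, so that $\beta>\alpha$. Write the generator of \eqref{ex} as $\sL_t=\sA_t+\sB$, where $\sA_t$ comes from $\sigma\,\dif L$ and $\sB$ is the generator of $Z$. By scaling, for $F\in C^2_b$ and $\ell>0$,
\begin{equation}\label{B}
\|\sB[F(\cdot/\ell)]\|_\infty\leq C_F\,\ell^{-\alpha}.
\end{equation}
The fields $\sigma$ below are bounded and continuous. So weak solutions exist from every starting point by (F2) and (F4). They are tight by (F1) when the starting points are bounded, and their weak limits are again solutions.

The fields and test functions involve only the first four coordinates in case (i), and the first two in case (ii). To ease notation we take $d=4$ and $d=2$; the proof in higher dimensions is the same.

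\subsection{The time-independent example}
Identify $\mR^4$ with $\mC^2$ and write $x=(x_1,x_2)$. Define $\sigma(0):=0$ and
$$
\sigma(x):=i\,k(x)\,x,\qquad k(x):=(|x|\wedge1)^\gamma/|x|.
$$
This field is bounded and $\gamma$-H\"older. For real $z$ we have $x+z\sigma(x)=(1+izk(x))x$. So the noise $L$ preserves the complex line through $x$ and increases $|x|$. We show that it carries the solution away from the origin before $Z$ can change that line by much.

Fix $\beta'\in(\alpha,\beta)$. For $t\in(0,1]$ and $j=1,2$, set
$$
f_j(t,x):=\frac{|x_j|^2}{t^{2/\beta'}+|x|^2}.
$$
For $x\neq0$, write $w:=|x_j|^2/|x|^2$ and $u:=|x|^2t^{-2/\beta'}$, so that $f_j=wu/(1+u)$. Then
$$
\partial_tf_j=-\frac2{\beta't}\,\frac{wu}{(1+u)^2},
$$
and
$$
f_j(t,x+z\sigma(x))-f_j(t,x)=\frac{wu\,z^2k^2}{(1+u)(1+u+uz^2k^2)}\geq\frac{wu}{(1+u)^2}\,\frac{z^2k^2}{1+z^2k^2}.
$$
If $\bar\alpha<2$, integrate this against the L\'evy measure of $L$. If $\bar\alpha=2$, take the second derivative at $z=0$. In both cases,
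$$
(\partial_t+\sA_t)f_j\geq\frac{wu}{(1+u)^2}\Big(c\,k(x)^{\bar\alpha}-\frac2{\beta't}\Big).
$$

For $|x|\leq1$ we have $k(x)^{\bar\alpha}=|x|^{-\beta}$. So the right side is non-negative if $|x|\leq c_1t^{1/\beta}$, where $c_1$ is a small constant. Elsewhere it is at least
$$
-\frac{C}{tu}\geq-Ct^{-1+2/\beta'-2/\beta}.
$$
At $x=0$ the left side vanishes. By \eqref{B}, $|\sB f_j|\preceq t^{-\alpha/\beta'}$. Consequently there is $\eta>0$ such that
\begin{equation}\label{sub}
(\partial_t+\sL_t)f_j\geq-Ct^{\eta-1}\qquad\text{on }(0,1]\times\mC^2.
\end{equation}

Let $X^{j,n}$ be a solution started at time $0$ from $e_j/n$, where $e_1,e_2$ is the standard basis of $\mC^2$. Then $f_j(t,X^{j,n}_t)\to1$ almost surely as $t\downarrow0$. It\^o's formula and \eqref{sub} give
$$
\mE f_j(t,X^{j,n}_t)\geq1-Ct^\eta,\qquad t\in(0,1],
$$
with $C$ independent of $n$. A subsequential weak limit $X^j$ solves \eqref{ex} and satisfies the same inequality for all but countably many $t$. Since $f_1+f_2\leq1$, the laws of $X^1$ and $X^2$ are different. This proves case (i).

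\subsection{The planar example}
Now $\bar\alpha=2$ and $\beta=2-2\gamma$. Identify $\mR^2$ with $\mC$, and choose $\chi\in C^\infty_c(\mC)$ with $\chi=1$ on $B(0,4)$. Define
$$
\sigma(t,x):=\Big(\frac2{\beta t}\Big)^{1/2}\chi\big(t^{-1/\beta}x\big)\,ix,\qquad0<t\leq1.
$$
Set $\sigma(0,\cdot):=0$, and $\sigma(t,\cdot):=\sigma(1,\cdot)$ for $t>1$. For $0<t\leq1$ we can write $\sigma(t,x)=t^{\gamma/\beta}\sigma(1,t^{-1/\beta}x)$. So $\sigma$ is bounded, continuous, and $\gamma$-H\"older in $x$ uniformly in $t$.

For $j\in\{1,3\}$, choose $F_j\in C^\infty_c((j-1,j+1))$ with $0\leq F_j\leq1=F_j(j)$, and put $f_j(t,x):=F_j(t^{-1/\beta}|x|)$. A radial function $f$ satisfies $(ix)\cdot\nabla^2f(x)(ix)=x\cdot\nabla f(x)$. Since $\chi(t^{-1/\beta}x)=1$ on the support of $f_j(t,\cdot)$, we get
$$
\sA_tf_j=\frac{x\cdot\nabla f_j}{\beta t}=-\partial_tf_j,\qquad0<t\leq1.
$$
By \eqref{B}, it follows that $|(\partial_t+\sL_t)f_j|\preceq t^{-\alpha/\beta}$.

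Let $X^{j,n}$ stay at the point $jn^{-1/\beta}$ until time $1/n$ and solve the SDE afterwards. By It\^o's formula,
$$
\mE f_j(t,X^{j,n}_t)\geq1-Ct^{1-\alpha/\beta},\qquad1/n\leq t\leq1.
$$
The coefficients are bounded, so a subsequential weak limit $X^j$ solves \eqref{ex} from time $0$. It satisfies the same inequality for all but countably many $t\in(0,1]$. Since $f_1+f_3\leq1$, the laws of $X^1$ and $X^3$ are different. This proves case (ii). \qed

\end{document}
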